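\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[The defect in Gromov's non-squeezing theorem]{The sharp order of the defect in Gromov's non-squeezing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Remove a closed set $E$ from the ball of radius $R$ in $\R^{2n}$ so that the rest embeds symplectically into the cylinder of radius $r<R$. For all $n\geq2$ and all radii, we show that the infimum of the $n$-dimensional Hausdorff measure, or Minkowski content, of $E$ is $(R/r)^n(R^2-r^2)^{n/2}$, up to constants depending only on $n$. In dimension four, the lower bound of Sackel, Song, Varolgunes and Zhu therefore has the right order exactly when $R/r$ stays bounded. The main point is the regime $R\to r$, where we bound even the Hausdorff content of $E$ from below.
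\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq 2$ and give $\R^{2n}=\C^n$ the symplectic form $\omega=\sum dx_j\wedge dy_j$. We write $B(\pi R^2)$ for the open ball of radius $R$ and $Z(\pi r^2)=\{|z_1|<r\}$ for the cylinder of radius $r$. When $R>r$, Gromov \cite{Gro85} proved that the ball has no symplectic embedding into the cylinder, although by Katok \cite{Kat73} all but an arbitrarily small volume of it does.

Call a relatively closed set $E\subset B(\pi R^2)$ a \emph{defect set for $(R,r)$} if $B(\pi R^2)\setminus E$ embeds symplectically into $Z(\pi r^2)$. Sackel, Song, Varolgunes and Zhu showed that such sets cannot be too small.

\begin{theorem}[{\cite[Theorem 1.4, Corollary 3.2]{SSVZ}}]\label{thm:ssvz}
If $n=2$, every defect set for $(R,r)$ has two-dimensional lower Minkowski content at least $\pi(R^2-r^2)$, and so has lower Minkowski dimension at least $2$.
\end{theorem}

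They asked what happens in higher dimensions and whether the content estimate is sharp \cite[Sections 6.1 and 6.5]{SSVZ}. Both are parts of one problem.

\begin{center}
\fbox{\parbox{0.8\textwidth}{\centering\textbf{Problem.} How does the size of the smallest defect set depend on the two radii?}}
\end{center}

We solve it up to dimensional constants. Put
\[
\fm(R,r)=\Big(\frac Rr\Big)^{n}\,(R^2-r^2)^{n/2}.
\]

\begin{theorem}\label{thm:main}
For every $n\geq2$ there are constants $c,C>0$ such that, for all $R>r>0$,
\[
c\,\fm(R,r)\ \leq\ \inf\{\cH^n(E): E\text{ is a defect set for }(R,r)\}\ \leq\ C\,\fm(R,r).
\]
The same holds with the lower or upper $n$-dimensional Minkowski content in place of the Hausdorff measure $\cH^n$.
\end{theorem}

In particular the least Hausdorff or Minkowski dimension of a defect set is $n$. For $n=2$, the bound of Theorem \ref{thm:ssvz} is off by a factor comparable to $(R/r)^2$. We do not find the best constants, so the question of exact equality in Theorem \ref{thm:ssvz} remains open when $R/r$ is not large. Theorem \ref{thm:main} has an obstructive and a constructive half, which we describe in turn.

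\subsection{The obstructive bound}
Let $\cH^n_\infty(E)$ be the Hausdorff content of $E$: the infimum of $\sum s_i^n$ over all countable covers of $E$ by open balls of arbitrary radii $s_i$.

\begin{theorem}\label{thm:content}
There is $c=c(n)>0$ such that every defect set $E$ for $(R,r)$ satisfies
\[
\cH^n_\infty(E)\geq c\,(R^2-r^2)^{n/2}.
\]
\end{theorem}

Thus removing $E$ from a ball of any size lowers its cylindrical capacity by at most $C\,\cH^n_\infty(E)^{2/n}$. This has the form of Viterbo's isoperimetric inequality for the displacement energy of Lagrangians \cite{Vit00}. The lower bound in Theorem \ref{thm:main} follows by packing. Earlier evidence for the role of dimension $n$ comes from Swoboda--Ziltener \cite{SZ}, who found non-squeezable sets of that dimension, and from Guggisberg--Ziltener \cite{GZ}, who squeezed bounded countably $n$-rectifiable $\cH^n$-null sets.

The proof of Theorem \ref{thm:ssvz} applies the waist inequality to a holomorphic foliation. We argue differently. Normalize $\pi(R^2-r^2)$ to be of order one. We exhibit an $n$-dimensional complex, of bounded geometry at unit scale, that retains the capacity of the ball up to a bounded error. We then move this complex off $E$. The difficulty in the second step is that the complex comes within distance of order $1/R$ of the boundary sphere, and it must stay in the ball.

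\subsection{The constructive bound}
In dimension four, two-dimensional defect sets were found for $R\leq\sqrt2\,r$ in \cite{SSVZ}, for $R<\sqrt3\,r$ in Brendel's appendix to that paper, and for all radii by Haim-Kislev--Hind--Ostrover \cite{HHO23} and Opshtein--Schlenk \cite{OS}. The Lagrangian examples descend from Biran's barriers \cite{Bir01}, and the sets in \cite{HHO23,HHO24} have codimension two in every dimension. For $n=2$ and $R/r$ bounded away from $1$, the upper bound in Theorem \ref{thm:main} follows from the products of grids in \cite{OS}. As $R\to r$ one needs defect sets that shrink. We obtain them from a small twisted grid near one point of the boundary sphere.

\begin{theorem}\label{thm:construct}
For all $R>r>0$ there is a finite union $E\subset\C^n$ of smoothly embedded compact Lagrangian cubes, of total volume at most $C(n)\,\fm(R,r)$, such that $B(\pi R^2)\setminus E$ embeds symplectically into $Z(\pi r^2)$. Moreover, for each neighbourhood $U$ of $E$, some symplectic embedding of the whole ball into $\C^n$ maps $B(\pi R^2)\setminus U$ into $Z(\pi r^2)$.
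\end{theorem}

The last assertion shows that these sets also serve for the extendable version of the problem posed in \cite[Section 6.4]{SSVZ}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:complex} builds the non-squeezable complex. Section \ref{sec:avoid} moves it off small sets and deduces the lower bounds. Theorem \ref{thm:construct} is proved in Section \ref{sec:construct}, and Section \ref{sec:questions} states two open problems.

\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $n$. We write $B_s(x)$ for an open Euclidean ball and $N_t(S)$ for the open $t$-neighbourhood of $S$. Action-angle coordinates are defined by $z_j=\sqrt{h_j/\pi}\,e^{2\pi i\theta_j}$, with $\theta\in T^n=\R^n/\Z^n$. Then $\omega=d\lambda_0$ for $\lambda_0=\sum h_jd\theta_j$, and Hamilton's equations are $\dot\theta=\partial_hH$, $\dot h=-\partial_\theta H$.

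A compact set $K\subset\C^n$ is \emph{$\Lambda$-regular} if, for all $x$ and all $0<s\leq\rho\leq1$, the set $K\cap B_\rho(x)$ can be covered by at most $\Lambda(\rho/s)^n$ balls of radius $s$. An $L$-bi-Lipschitz image of such a set is $\Lambda'$-regular with $\Lambda'=\Lambda'(n,\Lambda,L)$.

\subsection{Holomorphic curves}

\begin{theorem}[Gromov \cite{Gro85}; see {\cite[Section 9.3]{MS12}}]\label{thm:gromov}
Give $S^2\times T^{2n-2}$ the product of an area form and a constant symplectic form. For every compatible almost complex structure, each point lies on a holomorphic sphere in the class $[S^2\times\mathrm{pt}]$.
\end{theorem}

\begin{theorem}[Bishop \cite{Bis64}; see \cite{Chi89}]\label{thm:bishop}
\textup{(i)} Consider a sequence of effective analytic $1$-cycles of uniformly bounded area, defined on open sets that exhaust a K\"ahler manifold. A subsequence converges as currents to an effective analytic $1$-cycle, and the supports converge locally in the Hausdorff sense.

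\textup{(ii)} An analytic curve of finite Fubini--Study area in the complement of a hypersurface of $\CP^n$ is algebraic.
\end{theorem}

\subsection{The local lemma}

\begin{theorem}[Erd\H{o}s--Lov\'asz \cite{EL75}]\label{thm:lll}
Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $m\geq1$ of the others. If $4pm\leq1$, then with positive probability none of them occurs.
\end{theorem}

\subsection{Area-preserving maps}\label{ss:moser}
We use two standard consequences of Moser's argument; compare \cite[Section 3.1]{Sch05}. Bounded simply connected planar domains of equal area are symplectomorphic. Next, take two finite families of smooth closed discs in such a domain, both pairwise disjoint or both strictly nested, with corresponding areas equal. Then a compactly supported area-preserving diffeomorphism carries one family to the other. It can be chosen to depend smoothly on a real parameter if the discs do.

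\section{A complex that cannot be squeezed}\label{sec:complex}

This section proves the following statement.

\begin{theorem}\label{thm:complex}
There is $\Lambda=\Lambda(n)$ such that, for every integer $d\geq1$, the closed ball $\overline B(d+n)$ contains a $\Lambda$-regular compact set $K_d$ no neighbourhood of which embeds symplectically into $Z(d+1)$.
\end{theorem}

\subsection{Definition of the complex}
Put $\ell_j(h)=h_j-1$ for $1\leq j\leq n$ and $\ell_0(h)=d+n-\sum h_j$. Let $P\subset\R^n$ be the simplex on which all $\ell_j\geq0$. The hyperplanes $h_j=k^2$, for integers $1\leq k\leq d+n$, cut $P$ into cells. Let $\cA$ be the set of vertices of these cells. A vertex is determined by prescribing integer values for $n$ of the functions $h_1,\dots,h_n,\sum h_j$, so $\cA\subset\Z^n$.

The cells are the domains of linearity of the convex function $\sum_{j,k}|h_j-k^2|$. Let $\nu:\cA\to\R$ be a small generic perturbation of its restriction to $\cA$. Call a non-empty set $S\subset\cA$ a \emph{simplex} if some affine function is at most $\nu$ on $\cA$ and equals $\nu$ on $S$. These sets form a regular triangulation refining the subdivision into cells \cite[Section 2.3]{DRS}. That is, each simplex is affinely independent and lies in a cell. In action-angle coordinates define
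\[
Y=\bigcup_S\conv(S)\times S^\perp,\qquad
S^\perp=\{\theta\in T^n:\langle\alpha-\alpha',\theta\rangle\in\Z\text{ for all }\alpha,\alpha'\in S\}.
\]
This is a Lagrangian polyhedron in $P\times T^n\subset\overline B(d+n)$. It is a variant of the skeleton of Ruddat--Sibilla--Treumann--Zaslow \cite{RSTZ}, which Zhou \cite{Zho} realized as a Liouville skeleton. We prove directly the properties that we need.

\begin{lemma}\label{lem:regular}
There is a $\Lambda(n)$-regular compact set $K_d$ with $Y\subset K_d\subset\overline B(d+n)$ such that $H_1(Y)\to H_1(K_d)$ is zero.
\end{lemma}

\begin{proof}
Consider the polar rectangles $\{k^2\leq h\leq(k+1)^2,\ \frac l{4k}\leq\theta\leq\frac{l+1}{4k}\}\subset\C$, for integers $k\geq1$ and $l$. On each of them, $(h/k,k\theta)$ is a uniformly bi-Lipschitz chart onto a rectangle of size comparable to $1$. A \emph{block} is the intersection of $P\times T^n$ with a product of $n$ polar rectangles. Blocks are convex in action-angle coordinates, and a unit ball meets at most $C$ of them.

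Fix a block, with radial indices $k_1,\dots,k_n$. It meets $\conv(S)\times T^n$ for at most $C$ simplices $S$. For these, $|\alpha_j-\alpha_j'|\leq2k_j+3$ whenever $\alpha,\alpha'\in S$, so $\langle\alpha-\alpha',\theta\rangle$ varies by at most $C$ on the block. Hence $Y$ meets the block in at most $C$ convex polytopes of dimension at most $n$, which we call \emph{pieces}.

Choose one point in each non-empty intersection of a collection of blocks and pieces. Each block contains at most $C$ chosen points. Let $K_d$ be the union of $Y$, of all affine triangles (possibly degenerate) spanned in a block by three chosen points, and of the $n$ flat discs
\[
\{\pi|z_j|^2\leq1,\ z_i=\pi^{-1/2}\text{ for }i\neq j\}.
\]
Since $n\geq2$, this set is $\Lambda(n)$-regular.

Triangulate $P\times T^n$ so that blocks and pieces are subcomplexes. Send each vertex to the point chosen for the collection of all blocks and pieces containing it. Extending affinely gives a map from the $2$-skeleton to $K_d$. By convexity of the pieces, its restriction to the $1$-skeleton of $Y$ is homotopic in $Y$ to the inclusion. So a $1$-cycle in $Y$ that bounds in $P\times T^n$ also bounds in $K_d$. Finally, the boundaries of the $n$ discs lie in $Y$ and generate $H_1(P\times T^n)$.
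\end{proof}

\subsection{An affine variety near the complex}
Write points of $(\C^*)^n$ as $w_j=e^{2\pi(s_j+i\theta_j)}$. For a large parameter $\tau$ and $\alpha\in\cA$, put
\[
m_\alpha=e^{-\tau\nu(\alpha)}w^\alpha,\quad F=\sum m_\alpha,\quad M=\sum|m_\alpha|,\quad p_\alpha=\frac{|m_\alpha|}M,\quad e_\alpha=e^{2\pi i\langle\alpha,\theta\rangle},
\]
\[
f=F/M=\sum p_\alpha e_\alpha,\qquad\mu=\sum p_\alpha\alpha,\qquad u=\sum p_\alpha(f-e_\alpha)\alpha\in\C^n .
\]
Note that $|f|\leq1$ and $\sum p_\alpha(f-e_\alpha)=0$.

\begin{lemma}\label{lem:tropical}
\textup{(a)} For every neighbourhood $U'$ of $Y$ there is $\gamma>0$ such that, for all large $\tau$, the inequality $|f|\geq e^{-2\gamma}$ implies $(\mu,\theta)\in U'$.

\textup{(b)} For every $\gamma>0$ there is $c_1>0$ such that, for all large $\tau$, the inequality $|f|\leq e^{-\gamma}$ implies $|u|\geq c_1$.
\end{lemma}

\begin{proof}
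Take any sequence of parameters $\tau\to\infty$ and of points along which $p$ and $\theta$ converge. Let $S$ be the support of the limit of $p$. The affine functions $\ell(\alpha)=(2\pi\langle\alpha,s\rangle-\log M)/\tau$ satisfy $(\nu-\ell)(\alpha)=-\tau^{-1}\log p_\alpha\geq0$, and this tends to $0$ on $S$. The set of all restrictions $(\nu-\ell)|_S$, with $\ell\leq\nu$ affine, is an affine image of a polyhedron and hence closed. It therefore contains $0$, so $S$ is a simplex.

If $|f|\to1$, the limits of the $e_\alpha$, $\alpha\in S$, all agree. Then $(\mu,\theta)$ converges to a point of $\conv(S)\times S^\perp$. This proves (a). If $u\to0$, the affine independence of $S$ forces $f-e_\alpha\to0$ for $\alpha\in S$, so $|f|\to1$. This proves (b).
\end{proof}

We use the convention $d^c\varphi=-d\varphi\circ i$.

\begin{lemma}\label{lem:model}
For every neighbourhood $U$ of $Y$ there exist:
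\begin{itemize}
\item a simple normal crossing divisor $\Delta\subset\CP^n$ of degree $d+n+1$, with complement $W$;
\item a proper smooth function $\varphi:W\to[0,\infty)$ such that, for $\lambda=\frac1{2\pi}d^c\varphi$, the form $d\lambda$ dominates a positive multiple of the Fubini--Study form;
\item a number $T>0$ and an embedding $\iota:W\to U$ such that $\iota^*\lambda_0-e^{-T}\lambda$ is closed with integer periods.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a neighbourhood $U'\Subset U$ of $Y$, and fix $\gamma,c_1,\tau$ as in Lemma \ref{lem:tropical}. In this proof constants may depend on these data and on $d$.

Let $W=\{F\neq0\}\subset(\C^*)^n$, and put $w_0=1$. The complement $\Delta$ of $W$ in $\CP^n$ consists of the coordinate hyperplanes and the hypersurface $D$ of degree $d$ given by $\sum_\alpha e^{-\tau\nu(\alpha)}\prod_{j=0}^nw_j^{\ell_j(\alpha)}=0$. Approach a point of $D$ in the torus orbit belonging to a face $Q$ of $P$. In the limit, $p$ is supported on $Q$ and $f=0$, so (b) gives $\sum_{\alpha\in Q}p_\alpha e_\alpha\alpha\neq0$. This says that the equation of $D$, restricted to the orbit, has non-zero differential there. Hence $\Delta$ has simple normal crossings.

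For $0\leq j\leq n$ let $q_j=|w_j|^2/\sum_{i=0}^n|w_i|^2$. With a small $\kappa\in(0,1)$, define
\[
\psi=-\frac1{2(n+1)}\sum_{j=0}^n\log q_j,\qquad\varphi=-\log|f|+\kappa\psi .
\]
Then $\varphi$ is non-negative and proper on $W$. The function $\log M$ is convex in $s$, and $\psi$ is a Fubini--Study potential, so $d\lambda$ has the required lower bound. With $\beta=(q_j-\frac1{n+1})_{j=1}^n$ we have
\begin{equation}\label{eq:lambda}
\lambda=\langle h,d\theta\rangle-\tfrac1{2\pi}d\arg F,\qquad h(s)=\mu+\kappa\beta=\tfrac1{2\pi}\nabla_s(\log M+\kappa\psi).
\end{equation}
As $h$ is the gradient of a function with positive definite Hessian, $\iota_0=(h,\theta)$ embeds $W$ in $\C^n$. By (a), $\iota_0$ maps $\{\varphi\leq2\gamma\}$ into $U$ when $\kappa$ is small.

\smallskip\noindent\textbf{Claim.} For small $\kappa$ there is $c_3>0$ such that $|\nabla\varphi|^2\geq c_3e^{\varphi/2}$ on $\{\varphi\geq2\gamma\}$, in the K\"ahler metric of $d\lambda$.
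\smallskip

In the coordinates $(s,\theta)$ this metric is $G\oplus G$, where
\[
G=\partial h/\partial s=2\pi\operatorname{Cov}_p+4\pi\kappa\operatorname{Cov}_q .
\]
Here $p$ is viewed as a probability measure on $\cA$, and $q$ as one on the vertices of the standard simplex. In particular $G$ is bounded. Put $\xi=\frac1{2\pi}(\partial_s-i\partial_\theta)\varphi=u/f+\kappa\beta$. For every non-zero real linear form $l$,
\begin{equation}\label{eq:CS}
|\nabla\varphi|^2=4\pi^2\langle G^{-1}\xi,\bar\xi\rangle\geq|l(\xi)|^2/G(l,l).
\end{equation}

Let $\epsilon=\min_j\sqrt{q_j}$, so that $\psi\leq\log(1/\epsilon)$. Take an index $j$ attaining the minimum, and let $l$ be the linear part of $\ell_j$. Comparing $m_\alpha$ with the largest of the monomials at the vertices of $P$ shows that $p_\alpha\leq C\epsilon$ whenever $\ell_j(\alpha)\neq0$. Since $l(u)=\sum p_\alpha(f-e_\alpha)\ell_j(\alpha)$, we get
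\[
|l(u)|\leq C\epsilon,\qquad G(l,l)\leq C\epsilon,\qquad l(\beta)=\epsilon^2-\tfrac1{n+1},
\]
with $C$ independent of $\kappa$. Fix a small $c_2>0$, also independent of $\kappa$. There are three cases.
\begin{itemize}
\item If $\epsilon\leq c_2\kappa|f|$, then $|l(\xi)|\geq\kappa/(2n+2)$, so $|\nabla\varphi|^2\geq c\kappa^2/\epsilon$ by \eqref{eq:CS}.
\item If $\epsilon>c_2\kappa|f|$ and $|f|\leq e^{-\gamma}$, then (b) gives $|\xi|\geq c_1/(2|f|)$ for small $\kappa$, so $|\nabla\varphi|^2\geq c/|f|^2$.
\item If $\epsilon>c_2\kappa|f|$ and $|f|>e^{-\gamma}$, then $\varphi<\gamma+\kappa\log\frac{e^\gamma}{c_2\kappa}<2\gamma$ for small $\kappa$.
\end{itemize}
In the first two cases $|\nabla\varphi|^2\geq c_3\max(1/\epsilon,1/|f|)\geq c_3e^{\varphi/2}$, with $c_3$ depending on $\kappa$. This proves the Claim.

The Liouville field of $\lambda$ is $\nabla\varphi/2\pi$. Its backward flow $\phi_t$ exists for all $t\geq0$, because $\varphi$ is proper, and $\phi_t^*\lambda=e^{-t}\lambda$. Since $\int^\infty e^{-\varphi/2}d\varphi<\infty$, the Claim gives a time $T$ such that $\phi_T$ maps \emph{all} of $W$ into $\{\varphi\leq2\gamma\}$. By \eqref{eq:lambda}, the map $\iota=\iota_0\circ\phi_T$ has the required properties.
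\end{proof}

\subsection{Counting the ends of a curve}
The next lemma is the standard log canonical bound for covering families. Its use to obstruct holomorphic curves with few ends follows McLean \cite{McL14}. The conversion of ends into area below is in the spirit of Cieliebak--Mohnke \cite{CM18}.

\begin{lemma}\label{lem:log}
Let $W$ be as in Lemma \ref{lem:model}. Suppose each point of $W$ lies on a closed irreducible algebraic curve in $W$ whose normalization has first Betti number at most $b$. Then $b\geq d+1$.
\end{lemma}

\begin{proof}
Curves in $\CP^n$ form countably many algebraic families, which we stratify by the genus $g$ and the number $m\geq1$ of punctures of the normalization over $W$. One family with $2g+m-1\leq b$ is dominant. Normalize it, cut down its base and shrink the base. We obtain a smooth proper family $\mathcal C\to S$ of curves of genus $g$, with $S$ smooth of dimension $n-1$, and a generically finite map $e:\mathcal C\to\CP^n$ such that $\mathcal B=e^{-1}(\Delta)_{\mathrm{red}}$ is \'etale of degree $m$ over $S$. Pulling back logarithmic $n$-forms gives a non-zero map from $e^*K_{\CP^n}(\Delta)=e^*\mathcal O(d)$ to $K_{\mathcal C}(\mathcal B)$. Taking degrees on a general fibre yields $d\leq2g-2+m\leq b-1$.
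\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Take $K_d$ from Lemma \ref{lem:regular}. Suppose that $\Phi$ embeds a neighbourhood of $K_d$ symplectically into $Z(k)$, where $k$ is a positive integer. We show that $k\geq d+2$.

Choose a small neighbourhood $U$ of $Y$ that deformation retracts to $Y$. By Lemma \ref{lem:regular}, the closed form $\Phi^*\lambda_0-\lambda_0$ is exact on $U$. The set $\Phi(U)$ lies in the product of the open disc of area $k$ and a large cube. We view this product as a subset of $X=S^2\times T^{2n-2}$, with $S^2$ of area $k$. Apply Lemma \ref{lem:model} and put $\jmath=\Phi\circ\iota:W\to X$.

Fix $w\in W$. For each integer $t>\varphi(w)$, choose a compatible almost complex structure on $X$ equal to $\jmath_*i$ on $\jmath(\{\varphi\leq t\})$. Theorem \ref{thm:gromov} gives a holomorphic sphere $u_t$ of area $k$ through $\jmath(w)$. Then $v_t=\jmath^{-1}\circ u_t$ is a proper holomorphic map from an open subset of $S^2$ to $\{\varphi<t\}$. Its $d\lambda$-area is at most $e^Tk$.

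\smallskip\noindent\textbf{Claim.} If $t_0<t$ is a regular value of $\varphi\circ v_t$, each component $\Sigma$ of $\{\varphi\circ v_t\leq t_0\}$ has $b_1(\Sigma)\leq k-1$.
\smallskip

The compact surface $\Sigma\subset S^2$ has non-empty boundary, since $W$ is exact. Its boundary circles $\gamma_1,\dots,\gamma_m$ bound the complementary discs $D_1,\dots,D_m$. Orient $\gamma_i$ as part of $\partial\Sigma$ and put
\[
N_i=\int_{D_i}u_t^*\omega+e^{-T}\int_{\gamma_i}v_t^*\lambda .
\]
The first term is non-negative. The second is positive, because $\varphi\circ v_t$ has positive outward derivative along $\gamma_i$. Capping $u_t(\gamma_i)$ inside the product of the disc and the cube shows that $\int_{D_i}u_t^*\omega+\int_{\gamma_i}u_t^*\lambda_0$ is the area of a sphere in $X$, hence an integer. As $\jmath^*\lambda_0-e^{-T}\lambda$ has integer periods, $N_i$ is a positive integer. Stokes' theorem gives $\sum N_i=k$. So $m\leq k$, and $b_1(\Sigma)=m-1\leq k-1$.

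By Theorem \ref{thm:bishop}, a subsequence of the cycles defined by the $v_t$ converges to a cycle whose support $C_\infty\ni w$ is an algebraic curve in $W$. Let $\widetilde C$ be the normalization of an irreducible component through $w$. By Lemma \ref{lem:log}, it suffices to prove $b_1(\widetilde C)\leq k-1$.

We use rational homology. The space $C_\infty$ arises from its normalization by identifying finitely many points, so $H_1(\widetilde C)$ injects into $H_1(C_\infty)$. Choose a neighbourhood $V$ of $C_\infty$ in $W$ that retracts onto it. Remove from $\widetilde C$ small open discs around the punctures and around the preimages of singular points of $C_\infty$. This leaves a compact connected surface $C^\circ\subset C_\infty$, and $H_1(C^\circ)\to H_1(\widetilde C)$ is onto. Let $N\subset V$ be a thin closed normal disc bundle over $C^\circ$, meeting $C_\infty$ only in $C^\circ$. Choose $t_0>\max_N\varphi$ regular for all the functions $\varphi\circ v_t$.

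For large $t$ the image of $v_t$ misses the circle bundle of $N$. Projection therefore gives a proper map $v_t^{-1}(\operatorname{int}N)\to\operatorname{int}C^\circ$, and its degree is positive by the convergence of currents. Some component $\Sigma'$ has non-zero degree, so $H_1(\Sigma')\to H_1(C^\circ)$ is onto. Let $\Sigma\supset\Sigma'$ be the corresponding component of $\{\varphi\circ v_t\leq t_0\}$. For large $t$ we have $v_t(\Sigma)\subset V$. The image of $H_1(\Sigma)\to H_1(V)\to H_1(C_\infty)$ then contains $H_1(\widetilde C)$. By the Claim, $b_1(\widetilde C)\leq k-1$.
\end{proof}

\section{Moving the complex off a small set}\label{sec:avoid}

In this section $A=\pi R^2\geq4$, so that $R\geq1$. For $x\in B(A)$ put $\dep(x)=R-|x|$ and $t(x)=\min(1,\dep(x))$. Let $E\subset B(A)$ be relatively closed.

\begin{theorem}\label{thm:avoid}
For each $\Lambda\geq1$ there is $\eta=\eta(n,\Lambda)>0$ with the following property. If $K\subset\overline B(A-1)$ is $\Lambda$-regular and $\cH^n_\infty(E)<\eta$, then some symplectomorphism of $\C^n$ maps $K$ into $B(A)\setminus E$.
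\end{theorem}

It is essential that $\eta$ does not depend on $A$. We first deal with points near which $E$ is sparse at the scale $t(x)$.

\begin{lemma}\label{lem:local}
For each $\Lambda\geq1$ there is $\kappa=\kappa(n,\Lambda)\in(0,1)$ with the following property. If $K\subset B(A)$ is $\Lambda$-regular and
\begin{equation}\label{eq:sparse}
\cH^n_\infty\big(E\cap B_{t(x)}(x)\big)\leq\kappa\,t(x)^n
\end{equation}
for all $x\in K$, then a Hamiltonian diffeomorphism supported in $B(A)$ moves $K$ off $E$.
\end{lemma}

\begin{proof}
By Vitali's lemma, there are finitely many $x_i\in K$ such that the balls $B_{\rho_i}(x_i)$, with $\rho_i=t(x_i)/10$, cover $K$ and the balls $B_{\rho_i/5}(x_i)$ are disjoint. Call $i$ and $k$ neighbours if $B_{4\rho_i}(x_i)$ meets $B_{4\rho_k}(x_k)$. Since $t$ is $1$-Lipschitz, neighbours satisfy $\rho_k\leq3\rho_i$. So each index has at most $N=N(n)$ neighbours.

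Choose vectors $\xi_i$ independently and uniformly in $B_{\sigma\rho_i}(0)$, where $\sigma=\sigma(n)$ is small. Multiply the linear Hamiltonian that vanishes at $x_i$ and generates translation by $\xi_i$ by a rescaled standard cutoff, equal to $1$ on $B_{3\rho_i}(x_i)$ and supported in $B_{4\rho_i}(x_i)$. The time-one map $g_i$ is $2$-bi-Lipschitz, moves points by less than $\rho_i/(3N)$, and is translation by $\xi_i$ on $B_{2\rho_i}(x_i)$. Let $g$ be the composition of all the $g_i$ in a fixed order.

During this composition, a point of $B_{\rho_i}(x_i)$ stays in $B_{2\rho_i}(x_i)$ and is moved only by neighbours of $i$. On $B_{\rho_i}(x_i)$ we thus have $g(x)=g''(g'(x)+\xi_i)$, where $g'$ and $g''$ are $2^N$-bi-Lipschitz and depend only on the vectors of the other neighbours. Let $\mathcal E_i$ be the event that $g(K\cap B_{\rho_i}(x_i))$ meets $E$. It implies that $\xi_i$ lies in the set of differences
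\[
(g'')^{-1}\big(E\cap B_{2\rho_i}(x_i)\big)-g'\big(K\cap B_{\rho_i}(x_i)\big).
\]
By \eqref{eq:sparse}, we can cover $E\cap B_{2\rho_i}(x_i)$ by balls of radii $s_l$ with $\sum s_l^n\leq2\kappa(10\rho_i)^n$. For small $\kappa$ all $s_l\leq\rho_i$. By regularity, the set of differences has volume at most
\[
C\sum_l\Lambda(\rho_i/s_l)^ns_l^{2n}\leq C\Lambda\kappa\rho_i^{2n}.
\]
So $\mathcal E_i$ has probability at most $C\Lambda\kappa$. It is mutually independent of all but at most $N^2$ of the other events. For small $\kappa$, Theorem \ref{thm:lll} gives a choice with $g(K)\cap E=\emptyset$.
\end{proof}

Condition \eqref{eq:sparse} may fail near the boundary sphere. There we push the complex inwards. The next lemma shows that a dent of depth and width $s$ costs a capacity of order only $s^2$.

\begin{lemma}\label{lem:dent}
There is $L=L(n)\geq1$ with the following property. Let $b_1,\dots,b_n:\R/\Z\to[0,R/L]$ be smooth, with $|b_v'|\leq R^2$ and $\int b_v\leq\frac1{2n}$. Then there is an $L$-bi-Lipschitz symplectomorphism $\Psi$ of $\C^n$ such that, for $z\in\overline B(A-1)$ and $x=\Psi(z)$:
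\begin{enumerate}
\item[(i)] $x\in B(A)$ and $|x-z|\leq L\dep(x)$;
\item[(ii)] if $|z_v|\geq R/(2\sqrt n)$, then $2\pi R\dep(x)>b_v(\theta_v(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(h)=\chi_0(h/A)$, where $\chi_0:\R\to[0,1]$ is a fixed cutoff, equal to $1$ on $[\frac1{4n},1]$ and supported in $(\frac1{8n},2)$. Put $\beta_v=\int b_v$, and let $G_v$ be the periodic primitive of $b_v-\beta_v$ with $G_v(0)=0$. Then $|G_v|\leq\beta_v$. Define $\Psi_v:(h,\theta)\mapsto(\hat h,\hat\theta)$ by
\[
\hat h=h-\chi(h)\big(b_v(\hat\theta)-\beta_v\big),\qquad\theta=\hat\theta-\chi'(h)G_v(\hat\theta).
\]
For large $L$ we have $|\chi'G_v'|\leq\frac12$. Both $(h,\hat\theta)\mapsto(h,\theta)$ and $(h,\hat\theta)\mapsto(\hat h,\hat\theta)$ are then diffeomorphisms, with the same Jacobian $1-\chi'G_v'$. So $\Psi_v$ is an area-preserving diffeomorphism of $\C$, supported in the annulus $\frac A{8n}\leq h\leq2A$. There the coordinates $(h/R,R\theta)$ are uniformly bi-Lipschitz. In these coordinates both maps have uniformly bounded derivative, because $|b_v'|\leq R^2$, and Jacobian at least $\frac12$. Hence $\Psi=\prod\Psi_v$ is $C$-bi-Lipschitz.

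Put $S=\sum_v\chi(h_v(z))\,b_v(\theta_v(x))\geq0$. The formulas give
\[
2\pi R\,(R-|x|)\geq A-\pi|x|^2\geq1+S-\sum\beta_v\geq S+\tfrac12,\qquad|x-z|\leq\frac CR\big(S+\tfrac12\big).
\]
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avoid}]
Take $L$ from Lemma \ref{lem:dent}. Every $L$-bi-Lipschitz image of $K$ is $\Lambda'$-regular, with $\Lambda'=\Lambda'(n,\Lambda)$. Let $\kappa=\kappa(n,\Lambda')$ be as in Lemma \ref{lem:local}, and put $\eta=\varepsilon\kappa$ for a small $\varepsilon=\varepsilon(n,\Lambda)$. Call $x\in B(A)$ \emph{bad} if \eqref{eq:sparse} fails. It suffices to find an $L$-bi-Lipschitz symplectomorphism that maps $K$ into $B(A)$ and away from the bad points.

\emph{Step 1: covering the bad points.} We claim that they are covered by countably many balls $B_{r_j}(y_j)$ with
\begin{equation}\label{eq:badballs}
y_j\in\partial B(A),\qquad\sum r_j^n\leq C\varepsilon .
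\end{equation}
Cover $E$ by balls $B_{s_i}(x_i)$ with $\sum s_i^n<\eta$. If $x$ is bad and $t=t(x)$, then $t^n<\varepsilon<1$, so $t=\dep(x)$. Suppose first that $B_t(x)$ meets some $B_{s_i}(x_i)$ with $s_i\geq t$. Then $x$ is within $5s_i$ of a point of the sphere nearest to $x_i$. Such points $x$ are thus covered by one ball of radius $5s_i$ for each $i$.

Every other bad point satisfies $\sum_{x_i\in B_{2t}(x)}s_i^n>\kappa t^n$. By Vitali's lemma, there is a disjoint family of such balls $B_{2t}(x)$ whose fivefold enlargements cover these points. This family has $\sum t^n\leq\eta/\kappa=\varepsilon$. Each enlargement lies in a ball of radius $11t$ centred on the sphere. This proves \eqref{eq:badballs}. We take $\varepsilon$ so small that $2Lr_j\leq1/(2\sqrt n)$ for all $j$.

\emph{Step 2: a rotation.} For $0<s<1$, the set $K\cap N_1(\partial B(A))$ is covered by $C\Lambda R^{2n-1}s^{-n}$ balls of radius $s$. So the proportion of the sphere within distance $s$ of $K$ is at most $C\Lambda s^{n-1}$. For a Haar-random $g\in U(n)$, let
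\[
J=\{j:\dist(y_j,gK)\leq2Lr_j\}.
\]
The expectation of $\sum_{j\in J}r_j^2$ is at most $C\Lambda\sum r_j^{n+1}$. We may therefore fix $g$ with
\begin{equation}\label{eq:cost}
\sum_{j\in J}r_j^2\leq C\Lambda\varepsilon .
\end{equation}

\emph{Step 3: the dents.} For $j\in J$, choose an index $v(j)$ such that the $v(j)$-th coordinate of $y_j$ has modulus at least $R/\sqrt n$. The values of $\theta_{v(j)}$ on $B_{r_j}(y_j)$ form an arc $I_j$ of length at most $Cr_j/R$. The function
\[
\theta\mapsto\max\big(0,\ 2\pi Rr_j-R^2\dist(\theta,I_j)\big)
\]
is $R^2$-Lipschitz and has integral at most $Cr_j^2$. Let $b_v$ be a close smooth $R^2$-Lipschitz approximation from above to the supremum of these functions over the $j\in J$ with $v(j)=v$, an empty supremum being zero. By \eqref{eq:badballs} and \eqref{eq:cost}, Lemma \ref{lem:dent} applies when $\varepsilon$ is small. It gives a map $\Psi$ with $\Psi(gK)\subset B(A)$.

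Suppose that $x=\Psi(z)$ lies in $B_{r_j}(y_j)$ for some $z\in gK$ and some $j$. Then $\dep(x)<r_j$, and (i) gives $|z-y_j|\leq2Lr_j$. Hence $j\in J$ and $|z_{v(j)}|\geq R/(2\sqrt n)$. Now (ii) gives $\dep(x)>r_j$, a contradiction. So $\Psi(gK)$ contains no bad point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:content}]
The statement is invariant under scaling, so assume that $A=\pi R^2$ and $a=\pi r^2$ satisfy $A-a=n+2$. Let $d=\lceil a\rceil$. Then $A\geq4$ and $K_d\subset\overline B(d+n)\subset\overline B(A-1)$. If $\cH^n_\infty(E)<\eta(n,\Lambda(n))$, Theorem \ref{thm:avoid} moves $K_d$ into $B(A)\setminus E$. A neighbourhood of $K_d$ then embeds into $Z(a)\subset Z(d)$, contradicting Theorem \ref{thm:complex}.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:main}]
Let $E$ be a defect set. We have $\cH^n(E)\geq c\,\cH^n_\infty(E)$. Also, a maximal $t$-separated subset of $E$ has at least $t^{-n}\cH^n_\infty(E)$ points, so $\Vol(N_t(E))\geq c\,t^n\,\cH^n_\infty(E)$. For $R\leq2r$, Theorem \ref{thm:content} therefore gives
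\begin{equation}\label{eq:lower}
\cH^n(E)\geq c\,\fm(R,r),\qquad\Vol(N_t(E))\geq c\,\fm(R,r)\,t^n\quad(0<t\leq r).
\end{equation}
For $R>2r$, the ball contains at least $c(R/r)^{2n}$ balls of radius $2r$ whose centres are at least $6r$ apart. Each meets $E$ in a translate of a defect set for $(2r,r)$. Adding their contributions gives \eqref{eq:lower} again. The second inequality in \eqref{eq:lower} bounds the lower Minkowski content.
\end{proof}

\section{Squeezing the complement of a small grid}\label{sec:construct}

\subsection{Products of planar cells}
For $n=2$ and complements of regular grids, the first assertion below is due to Opshtein--Schlenk \cite{OS}, with the better constant $a_1+a_2$. We give a proof by folding, in the manner of \cite{Sch05}, that can be iterated.

\begin{proposition}\label{prop:product}
Let $D\subset\C$ be an open round disc. For $1\leq j\leq n$, let $\Omega_j\Subset D$ be an open set with finitely many components, each simply connected and of area less than $a_j$. Then
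\[
X=\{z\in D^n:z_j\in\Omega_j\text{ for some }j\}
\]
embeds symplectically into $Z=Z(a_1+4a_2+\dots+4a_n)$. Each compact subset of $X$ is mapped into $Z$ by a symplectic embedding $D^n\to\C^n$.
\end{proposition}

Call a planar set \emph{$a$-small} if it is a finite disjoint union of smooth closed discs, each of area less than $a$.

\begin{lemma}\label{lem:fold}
Let $C_1\subset D$ be $a$-small and let $C_2\subset D$ be $b$-small. There is a symplectic embedding $D\times D\to\C^2$ with bounded image that maps $(C_1\times D)\cup(D\times C_2)$ into $C_3\times\C$, where $C_3$ is a smooth closed disc of area less than $a+4b$.
\end{lemma}

\begin{proof}
We first arrange the two factors using Section \ref{ss:moser}. Choose $a'<a$ such that $C_1$ is $a'$-small. Let $\epsilon>0$ be small and let $N$ be a large integer. Embed the first copy of $D$ in the rectangle $\{0<t<a',\ 0<s<N\}$, with form $dt\wedge ds$, so that $C_1$ avoids the set where $s\in[0,\epsilon]+\Z$.

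In the strip $\{(p,q):0<q<1\}$, with form $dp\wedge dq$, choose strictly nested rounded rectangles $\Delta_1,\dots,\Delta_N$ such that $\Delta_l$ has area $lb$ and
\[
\Delta_l\subset\{p<lb\},\qquad Q_l:=[lb+\epsilon,(l+1)b-\epsilon]\times[\epsilon,1-\epsilon]\subset\operatorname{int}\Delta_{l+1}\quad(l<N).
\]
The areas can be adjusted by extending the rectangles into $\{p<0\}$. As in Traynor's construction \cite{Tra95}, let $\sigma$ be an area-preserving embedding of the round disc $\{h\leq Nb\}$ that maps each $\{h\leq lb\}$ onto $\Delta_l$. Then $p\circ\sigma<h+b$ everywhere, and $lb<h<(l+1)b$ on $\sigma^{-1}(Q_l)$. Embed the second copy of $D$ in $\{h<Nb\}$ so that the $l$-th disc of $C_2$ lies in $\sigma^{-1}(Q_l)$. Choose a smooth function $k(h)$ with $h-2b\leq k(h)\leq h$ that vanishes near $0$ and equals $lb$ near $h(\sigma^{-1}(Q_l))$.

Let $g_1,g_2:\R\to\R$ be smooth and non-decreasing, with $g_i(0)=0$ and $g_i(s+1)=g_i(s)+1$. We require $g_1'$ to be supported in $(0,\frac\epsilon2)+\Z$, and $g_2'$ in $(\frac\epsilon2,\epsilon)+\Z$. Apply in turn the symplectic maps
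\begin{align*}
(t,s,h,\theta)&\mapsto\big(t+g_1'k+g_2'\,(h-k),\ s,\ h,\ \theta-g_1k'-g_2\,(1-k')\big),\\
(t,s,h,\theta)&\mapsto\big(t,\ s,\ \sigma(h,\theta)\big),\\
(t,s,p,q)&\mapsto\big(t+g_1'\,(3b-p),\ s,\ p,\ q+g_1\big),
\end{align*}
where $g_i=g_i(s)$ and $k=k(h)$. The first is smooth at $h=0$ because $k$ vanishes near there. The first coordinate of the composition is
\[
\hat t=t+g_1'\,(3b+k-p)+g_2'\,(h-k).
\]
It is positive, since $k\leq h$ and $p<h+b\leq k+3b$.

On the image we have $0<q-g_1(s)<1$, so the image is disjoint from its non-trivial integer translates in $s$. We may thus reduce $s$ modulo $1$ and read $(\hat t,s)$ as action-angle coordinates on $\C\setminus\{0\}$. This gives a symplectic embedding of $D\times D$ with bounded image.

On $C_1\times D$ we have $\hat t=t<a'$. Now let the second coordinate lie in the $l$-th disc of $C_2$. Then $h-k<b$ and $k'=0$. If $g_1'(s)\neq0$, then $g_2(s)\in\Z$, so the first map does not move the second coordinate, and $p>lb=k$. In all cases
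\[
\hat t\leq a'+3b\,g_1'(s)+b\,g_2'(s).
\]
This inequality defines a smooth closed disc of area $a'+4b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
Enlarging $D$, choose $a_j$-small sets $C_j\subset D$ with one disc of larger area for each component of $\Omega_j$. Apply Lemma \ref{lem:fold} successively to the pairs of coordinates $(1,2),\dots,(1,n)$, using a larger ambient disc each time, and make the final disc round. We get a symplectic embedding $\Xi:D^n\to\C^n$ that maps $\{z:z_j\in C_j\text{ for some }j\}$ into $Z$.

Exhaust each component of $\Omega_j$ by a smooth increasing family of closed discs, indexed by $t\geq0$. By Section \ref{ss:moser}, there is a smooth family $\gamma_{j,t}$ of area-preserving diffeomorphisms of $D$ taking these discs into $C_j$. Put $\Phi_t=\Xi\circ\prod_j\gamma_{j,t}$. Every compact subset of $X$ is mapped into $Z$ by $\Phi_t$ for all large $t$. This proves the second assertion.

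For the first, we use the limiting argument of Pelayo--V\~u Ng\d{o}c \cite{PV}. Take an exhaustion of $X$ by compact sets $X_i\subset\operatorname{int}X_{i+1}$, and increasing times $t_i$ with $\Phi_t(X_i)\subset Z$ for $t\geq t_i$. The isotopy $\Phi_t$ is Hamiltonian, as $D^n$ is simply connected. Cutting off its Hamiltonian near the trace of $X_i$ gives a symplectomorphism $\sigma_i$ of $Z$ with $\sigma_i\circ\Phi_{t_i}=\Phi_{t_{i+1}}$ on $X_i$. The embeddings $\sigma_1^{-1}\circ\dots\circ\sigma_{i-1}^{-1}\circ\Phi_{t_i}:\operatorname{int}X_i\to Z$ extend one another, so together they embed $X$.
\end{proof}

\subsection{Placing the grid}

\begin{proof}[Proof of Theorem \ref{thm:construct}]
Scale so that $\pi R^2=1$ and $\pi r^2=1-\delta$. We find $E$ and a symplectomorphism of $\C^n$ that maps $\overline B(1)\setminus E$ into a set $X$ as in Proposition \ref{prop:product}, with $a_1+4\sum_{j\geq2}a_j=1-\delta$. Both assertions then follow from that proposition.

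\emph{Case 1: $\delta>1/400$.} Take a square grid in $\C$ with squares of area $(1-\delta)/(4n)$. Let each $\Omega_j$ be the union of the open squares whose closures meet $\{|z|\leq R\}$, and let $\Gamma$ be the union of their sides. Put $a_j=(1-\delta)/(4n-3)$ and $E=\Gamma^n$. Then $\overline B(1)\setminus E\subset X$. The set $E$ consists of at most $C(R/r)^{2n}$ Lagrangian cubes of volume at most $Cr^n$. Since $R^2-r^2\geq R^2/400$, the total volume is at most $C\,\fm(R,r)$.

\emph{Case 2: $\delta\leq1/400$.} The part of the ball outside the cylinder is spread along a whole circle. We first gather it into a small finger. Let $(h,\theta)$ be the action-angle coordinates of $z_1$, and let $u=\pi\sum_{j\geq2}|z_j|^2$. Fix the following smooth functions:
\begin{itemize}
\item $k_0:[0,\infty)\to[0,3]$, equal to $3$ on $[0,3]$ and to $0$ on $[4,\infty)$;
\item $b_0:\R\to[0,1]$, supported in $(-1,1)$ and of integral $1$;
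\item $\chi:\R\to[0,1]$, equal to $1$ on $[\frac12,2]$ and supported in $(\frac14,3)$.
\end{itemize}
Put $k(u)=\delta k_0(u/\delta)$, and $b(\theta)=\delta^{-1/2}b_0(\theta/\sqrt\delta)$ for $|\theta|\leq\frac12$. Let $G$ be the periodic primitive of $1-b$ with $G(0)=0$. Let $\Theta$ be the time-one map of
\[
H=\chi(h)\,G(\theta)\,k(u).
\]
For $i=0,1,2$, the Euclidean derivatives of order $i$ of $\chi(h)G(\theta)$ are $O(\delta^{-i/2})$, and those of $k(u)$ are $O(\delta^{1-i/2})$. So the Hessian of $H$ is bounded independently of $\delta$, and $\Theta$ is $C$-bi-Lipschitz.

The flow preserves $u$, and $|\dot h|\leq3\sqrt\delta\leq0.15$. Take a point of $\overline B(1)$, and let $\hat h$ be the value of $h$ at its image. If $h\leq\frac34$, then $\hat h\leq0.9$. Otherwise $\chi=1$ near the trajectory, so $\theta$ is constant along it. Since $h\leq1-u$ and $u+k(u)\geq3\delta$, we then have
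\[
\hat h=h-k(u)+k(u)b(\theta)\leq1-3\delta+k(u)b(\theta).
\]
Hence every point of $\Theta(\overline B(1))$ satisfies either $h<1-2\delta$, or
\begin{equation}\label{eq:finger}
1-2\delta\leq h<1-2\delta+3\sqrt\delta,\qquad|\theta|<\sqrt\delta,\qquad u<4\delta .
\end{equation}

Let $\Omega_1$ be the union of the disc $\{h<1-2\delta\}$ and the finger
\[
\{1-2\delta<h<1-2\delta+3\sqrt\delta,\ |\theta|<\sqrt\delta\},
\]
which has area $6\delta$. The two are separated by the arc $\gamma=\{h=1-2\delta,\ |\theta|\leq\sqrt\delta\}$. Put $a_1=1-\frac32\delta$. For $j\geq2$, define $\Omega_j$ as in Case 1 but with squares of area $\delta/(8n)$, and put $a_j=\delta/(8n-8)$. Let $\Gamma_0$ be the union of those sides of the grid that meet $\{|z|\leq2\sqrt\delta\}$, and set
\[
E=\Theta^{-1}\big(\gamma\times\Gamma_0^{\,n-1}\big).
\]
By \eqref{eq:finger}, $\Theta$ maps $\overline B(1)\setminus E$ into $X$. The set $E$ consists of at most $C$ Lagrangian cubes, each of volume at most $C\delta^{n/2}\leq C\,\fm(R,r)$.
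\end{proof}

The Hausdorff measure and the upper Minkowski content of a finite union of embedded compact cubes are at most their total volume. So Theorem \ref{thm:construct} gives the upper bounds in Theorem \ref{thm:main}, whose proof is now complete.

\section{Further questions}\label{sec:questions}

\subsection{The best constant}
For $n=2$ and $R=\sqrt2\,r$, the Lagrangian disc of \cite[Theorem 1.3]{SSVZ} is a defect set of area exactly $\pi\,\fm(R,r)$. As $R\to r$, the same expression is asymptotic to the bound of Theorem \ref{thm:ssvz}. Our covering arguments lose too much to decide the following.

\begin{question}
For $n=2$, does every defect set satisfy $\cH^2(E)\geq\pi\,\fm(R,r)$?
\end{question}

\subsection{Other capacities}
Theorem \ref{thm:content} concerns the cylindrical capacity, and its proof does not produce a large ball in the complement of $E$. The next question is a quantitative form of a conjecture in \cite{GZ}.

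\begin{question}
Is the Gromov width of $B(A)\setminus E$ at least $A-C(n)\,\cH^n(E)^{2/n}$ for every closed set $E$?
\end{question}

\end{document}
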